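\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\E{\mathbb E}\def\P{\mathbb P}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\one{\mathbf 1}\def\eps{\epsilon}
\def\cA{\mathcal A}\def\cF{\mathcal F}\def\cI{\mathcal I}
\def\cK{\mathcal K}\def\cL{\mathcal L}

\begin{document}
\title{Weakly asymmetric bridges\\ and the KPZ fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study corner growth on bridges of length $2N$ with an asymmetry of order $N^{-\alpha}$. Labb\'e proved that, for $\alpha\le1/3$, the flat bridge fluctuates according to the KPZ equation at times of order $N^{4\alpha}$. We identify its fluctuations at the hydrodynamic time $N^{1+\alpha}$ for every $\alpha\in(0,1)$, including at the fronts and at the terminal time. They are given by the KPZ fixed point when $\alpha<1/3$ and are Gaussian when $\alpha>1/3$. The main step is to show that the weakly asymmetric exclusion process, started from general deterministic data, converges to the directed landscape on every time scale longer than that of the KPZ equation.
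\end{abstract}

\tableofcontents

\section{Introduction}

Call \emph{path} a map $h:\Z\to\Z$ with $h(0)$ even and slopes $\sigma_k=h(k)-h(k-1)=\pm1$. Given $\delta\ge0$, attach to each site two independent Poisson clocks, of rates $1+\delta$ and $\delta$. A ring of the first raises a local minimum at that site by $2$, and a ring of the second lowers a local maximum by $2$. The resulting process $h_s$ is the height function of the asymmetric simple exclusion process, and $\delta=0$ is the TASEP. The \emph{bridge} $S_s$ is defined on $\{0,\dots,2N\}$, vanishes at both ends, and uses the clocks at $1,\dots,2N-1$. All our processes are driven by the same clocks. We write
\[
\tau=e^{-2\gamma}=\frac{\delta}{1+\delta},\qquad \Lambda(k)=k\wedge(2N-k),
\]
and note that $\gamma^{-1}\le1+2\delta$. For bridges we always take $\gamma=2(2N)^{-\alpha}$ with $\alpha\in(0,1)$.

This is the chain of Labb\'e~\cite{Lab}, sped up by $1+2\delta\sim(2N)^\alpha/2$. For the flat initial condition $S_0(k)=k\bmod2$, he proved that $S_{4Nt}(2Nx)/2N$ tends to $x\wedge(1-x)\wedge t$. Growth therefore stops at $t=1/2$. He also proved that, for $\alpha\le1/3$ and before growth stops, the fluctuations at times $s\asymp\delta^3$ solve the KPZ equation. These times are comparable to the duration of the growth only when $\alpha=1/3$. Our aim is to describe the whole growth, for every $\alpha$.

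We denote by $\cL(x,t';y,t)$ the directed landscape of Dauvergne, Ortmann and Vir\'ag~\cite{DOV}, and set
\[
\cL_{t',t}f(y)=\sup_x\big(f(x)+\cL(x,t';y,t)\big),\qquad\cL_t=\cL_{0,t},\qquad \cL_0f=f.
\]
Then $t\mapsto\cL_tf$ is the KPZ fixed point of Matetski, Quastel and Remenik~\cite{MQR} started from $f$.

\subsection{Fluctuations of the flat bridge}

Set
\[
\ell=(2N)^{\frac13\vee\frac{1+\alpha}4},\qquad
u^N(t,x)=\frac{2Nt-S_{4Nt}(N+x\ell^2)}{\ell},
\]
where paths are interpolated linearly. With $\dot W$ a space-time white noise, define a field $u$ on $[0,\infty)\times\R$ as follows.
\begin{itemize}
\item If $\alpha<1/3$, then $u(t,x)=(\cL_t0)(x/2)$ is the flat KPZ fixed point.
\item If $\alpha=1/3$, then $u=\frac12\log Z+\frac t3$, where $\partial_tZ=\frac12\partial_x^2Z+2Z\dot W$ and $Z(0,\cdot)=1$.
\item If $\alpha>1/3$, then $\partial_tu=\frac12\partial_x^2u+\dot W$ and $u(0,\cdot)=0$.
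\end{itemize}

\begin{theorem}[The three regimes]\label{Th:Flat}
Let $\alpha\in(0,1)$ and let $S_0$ be flat.
\begin{enumerate}
\item[(i)] On $[0,1/2)\times\R$, the finite-dimensional distributions of $u^N$ converge to those of $u$. For $\alpha\le1/3$ the convergence in law holds for the locally uniform topology.
\item[(ii)] Let $t_N\to t\in(0,\infty)$ and let $k_N\in\{0,\dots,2N\}$ be arbitrary. There are random variables $X_N$ converging in law to $u(t,0)$ such that
\[
S_{4Nt_N}(k_N)=-\frac1\gamma\log\Big(e^{-\gamma k_N}+e^{-\gamma(2N-k_N)}+e^{-\gamma(2Nt_N-\ell X_N)}\Big)+o_\P(\ell).
\]
\item[(iii)] In the sense of finite-dimensional distributions in $(r,x)\in\R^2$,
\[
\frac{N-S_{2N+2r\ell}(N+x\ell)}{\ell}\longrightarrow
\begin{cases}
|x|\vee\big(u(\frac12,0)-r\big),&\alpha<1/3,\\[2pt]
\frac12\log\big(2\cosh2x+e^{2(u(\frac12,0)-r)}\big),&\alpha=1/3.
\end{cases}
\]
\end{enumerate}
\end{theorem}

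Part (i) for $\alpha=1/3$ is Labb\'e's result. Part (iii) describes the sudden vanishing that he observed. The fluctuations disappear in a window of relative length $N^{-2/3}$, and the terminal value of $u$ acts as a random delay. For $\alpha<1/3$, twice this delay has the GOE Tracy--Widom law.

\subsection{General initial conditions}

Fix a slope $v\in(-1,1)$, put $\chi=1-v^2$ and let $\eps>0$. The \emph{profile at time $t$} of a path $h$ is
\[
x\mapsto\eps^{1/2}\Big(vk+\frac{\chi s}2-h(k)\Big),\qquad\text{where}\quad
s=\frac{2t}{\chi^2\eps^{3/2}},\quad k=vs+\frac{2x}{\chi\eps}.
\]
If the process on $\Z$ has profile $f$ at time $t'$, we let $H_{t',t}f$ be its profile at time $t$, and we put $H_t=H_{0,t}$. We let $\eps\to0$ and allow $\delta>0$ to vary, subject to one of the conditions
\begin{align}
\delta\,\eps^{1/2}&\to0,\label{Eq:Sharp}\\
\delta\,\eps^{1/2}\log(1/\eps)&\to0.\label{Eq:Log}
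\end{align}
The first says exactly that $s\gg\delta^3$.

\begin{theorem}[Directed landscape]\label{Th:DL}
Assume \eqref{Eq:Sharp}. Consider countably many data, each made of times $t'<t$ and deterministic profiles $f^\eps$ at time $t'$ such that
\begin{equation}\label{Eq:Growth}
f^\eps(x)\le A+ax^2\quad\text{for all }x\text{ and }\eps,\qquad\text{with }0<a<1/(t-t').
\end{equation}
\begin{enumerate}
\item[(a)] If each $f^\eps$ converges locally uniformly to some $f$, then $H_{t',t}f^\eps\to\cL_{t',t}f$ in law in $C(\R)$. The convergence is joint over all the data, with a single landscape $\cL$.
\item[(b)] Under \eqref{Eq:Log}, the same holds if $f\not\equiv-\infty$ is upper semicontinuous and $f^\eps\to f$ in the hypograph sense. This means that for each $x$ we have $\limsup f^\eps(x_\eps)\le f(x)$ for all $x_\eps\to x$, and $f^\eps(x_\eps)\to f(x)$ for some $x_\eps\to x$.
\item[(c)] Under \eqref{Eq:Log}, and for $t'=0$, the convergence in (a) holds for the locally uniform topology in $(t,x)\in[0,1/a)\times\R$.
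\end{enumerate}
\end{theorem}

\begin{corollary}[Bridges]\label{Cor:Bridge}
Let $S_0$ be the restriction of a path $h_0$, and centre the rescaling at a point $(k_N,S_0(k_N))$. Let $\eps=\eps_N$ satisfy $\eps^{-3/2}=O(N)$, and suppose that the profiles of $h_0$ satisfy the assumptions of Theorem~\ref{Th:DL} with $t'=0$. Suppose also that, for some $c>0$, at the final time $s$,
\[
S_0(k_N)+\tfrac12(1+v^2)s\le\Lambda(k_N+vs)-cN.
\]
Then the conclusions of Theorem~\ref{Th:DL} hold for the bridge up to that time.
\end{corollary}

The last assumption says that the characteristic has not reached the maximal bridge $\Lambda$. Without it, Proposition~\ref{Prop:Wall} still gives $S=h\wedge\Lambda+O_\P(N^\alpha)$, for every initial bridge.

Condition \eqref{Eq:Sharp} cannot be relaxed: when $\delta\eps^{1/2}$ has a positive limit, Bertini and Giacomin~\cite{BG} obtain the KPZ equation. With the clock of~\cite{Lab}, the flat bridge thus follows the KPZ fixed point on every time scale much longer than $N^{4\alpha}$, until growth stops. On the hydrodynamic scale, \eqref{Eq:Log} holds for all $\alpha<1/3$. We do not claim that \eqref{Eq:Log} is optimal, but (b) needs more than \eqref{Eq:Sharp}. Indeed, on the scale of the KPZ equation a wedge requires a diverging logarithmic recentring~\cite{ACQ}, and this persists if $\delta\eps^{1/2}\to0$ slowly enough.

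For fixed $\delta$, convergence to the directed landscape is due to Aggarwal, Corwin and Hegde~\cite{ACH1,ACH2}, following Quastel and Sarkar~\cite{QS}. The long-time limit of the KPZ equation is treated in~\cite{QS,Vir,Wu}. By a diagonal argument these works cover unspecified neighbourhoods of the two ends of the range $1\ll\delta\ll s^{1/3}$. This gives no $\alpha\in(0,1/3)$ on the hydrodynamic scale. For related results on the mixing of the bridge, see~\cite{LL,HN}.

Our proof compares the stationary process with the TASEP through Duhamel's formula, an idea of~\cite{QS}. We bound the error by the Harris inequality. A correlation inequality is also used in the preprint~\cite{Gen}, to compare the continuum equation at two viscosities. For $\delta>0$ the exclusion process has no variational or polymer representation from which to read off the required monotonicity. We obtain it from a duality, in Lemma~\ref{Lem:Influence}. We then pass to deterministic data by conditioning the stationary process, as in~\cite{ACH2}, and identify the joint limit by a theorem of Dauvergne and Zhang~\cite{DZ}.

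\bigskip

Section~\ref{Sec:Wall} relates the bridge to the process on $\Z$, and Section~\ref{Sec:Comp} contains the comparison with the TASEP. Theorems~\ref{Th:DL} and~\ref{Th:Flat} are proved in Sections~\ref{Sec:DL} and~\ref{Sec:Flat}. Two estimates are deferred to the Appendix.

Throughout, we use standard properties of the clock construction. It commutes with vertical shifts, and it preserves the order of heights and the order of slopes. For fixed $\delta$ and bounded $s$, the increment $h_s(k)-h_0(k)$ has Poisson tails. It depends on slopes at distance more than $R$ from $k$ with a probability that is superexponentially small in $R$. This justifies the Kolmogorov equations and the summations by parts in infinite volume.

\section{The effect of the boundary}\label{Sec:Wall}

Let $\kappa=\sqrt{\delta(1+\delta)}$ and $\lambda=2\kappa(\cosh\gamma-1)=\tanh(\gamma/2)$. Put $\cA=\kappa\Delta-\lambda$, where $\Delta$ is the discrete Laplacian. Let $\zeta$ be $e^{-\gamma h}$, or $e^{-\gamma S}$ at interior sites. Inspecting the four local shapes gives G\"artner's identity~\cite{Gar}:
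\begin{equation}\label{Eq:HC}
d\zeta=\cA\zeta\,ds+dM,\qquad
d\langle M(k)\rangle=\Big(\frac{\one_{\min\text{ at }k}}{1+\delta}+\frac{\one_{\max\text{ at }k}}{\delta}\Big)\zeta(k)^2ds.
\end{equation}
The martingales at distinct sites are orthogonal. The functions $e^{\pm\gamma k}$ are annihilated by $\cA$, and so is
\[
w(k)=e^{-\gamma k}+e^{-\gamma(2N-k)}.
\]

\begin{proposition}\label{Prop:Wall}
Let $S_0$ be any bridge and $h_0$ any path extending it. For all $s\ge0$ and $0\le k\le2N$,
\begin{equation}\label{Eq:Wall}
\E\big|e^{-\gamma S_s(k)}-e^{-\gamma h_s(k)}\big|\le3w(k),\qquad
\E\,e^{\gamma|S_s(k)-h_s(k)\wedge\Lambda(k)|}\le7.
\end{equation}
Moreover, for all $c,C>0$, with probability tending to one we have $S_s(k)=h_s(k)$ at all points such that $s\le CN$ and $h_s(k)\le\Lambda(k)-cN$.
\end{proposition}

\begin{proof}
After a ring at $k$, both $S$ and $h$ lie between the updates of $S\wedge h$ and $S\vee h$. The drift of $|e^{-\gamma S}-e^{-\gamma h}|$ is therefore at most
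\[
\cA e^{-\gamma(S\wedge h)}-\cA e^{-\gamma(S\vee h)}=\cA|e^{-\gamma S}-e^{-\gamma h}|.
\]
So its expectation is a subsolution of $\partial_s=\cA$ that vanishes at time $0$. Since $e^{-\gamma h_0(k)}\le e^{\gamma k}+e^{-\gamma k}$, we have $\E e^{-\gamma h_s(0)}\le2$, and likewise at $2N$. The boundary values are thus at most $3$, and the maximum principle gives the first bound.

Put $Y=e^{\gamma(\Lambda-S)}\ge1$ and $Y'=e^{\gamma(\Lambda-h)}$, so that $\E|Y-Y'|\le6$. The second bound follows from
\[
e^{\gamma|S-h\wedge\Lambda|}-1\le|Y-Y'\vee1|\le|Y-Y'|.
\]
On the event $\{S_s(k)\ne h_s(k),\ h_s(k)\le\Lambda(k)-cN\}$ we have $|Y-Y'|\ge(1-\tau)e^{c\gamma N}$. This event has probability at most $6(1+\delta)e^{-c\gamma N}$. Once it occurs, it lasts until the next ring at $k$. Its union over $k$ and $s\le CN$ therefore costs only a polynomial factor in $N$, while $\gamma N\asymp N^{1-\alpha}$.
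\end{proof}

For $\alpha\ge1/3$, an error of order $\gamma^{-1}$ is too large at the fronts, and we need a refinement.

\begin{proposition}\label{Prop:Soft}
Let $S_0$ and $h_0$ be flat, and put $U_s=e^{-\gamma S_s}-e^{-\gamma h_s}-w$. For $N$ large and all $s\ge s_1:=4\lambda^{-1}\log(1/\gamma)$,
\[
\E|U_s(k)|\le C\sqrt{\gamma\log(1/\gamma)}\,\big(w(k)+e^{-\lambda s}\big),\qquad0\le k\le2N.
\]
\end{proposition}

\begin{proof}
Let $r=s-s_1$ and let $\cF_r$ be the past at time $r$.

\emph{The conditional mean.} We have $\E e^{-\gamma h_r}\le e^{-\lambda r}$, and $\E e^{-\gamma S_r}\le w+e^{-\lambda r}$ by the maximum principle. Also $e^{-\gamma S}\ge e^{-\gamma\Lambda}$ and $0\le w-e^{-\gamma\Lambda}\le e^{-\gamma N}$. Hence $\E|U_r|\le2e^{-\lambda r}+2e^{-\gamma N}$. On the other hand $\E|U_r|\le4w$ by \eqref{Eq:Wall}. Together these give
\[
\E|U_r|\le3e^{-\lambda r/2}\tilde w+2e^{-\gamma N},\qquad\tilde w(k)=e^{-\gamma k/2}+e^{-\gamma(2N-k)/2}.
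\]
The function $\rho\mapsto\E|\E[U_{r+\rho}|\cF_r]|$ is a subsolution, with boundary values at most $e^{-\lambda(r+\rho)}+e^{-2\gamma N}$. Since $\cA\tilde w\le-\frac34\lambda\tilde w$, it stays below
\[
3e^{-\lambda r/2-3\lambda\rho/4}\tilde w+2e^{-\gamma N-\lambda\rho}+e^{-2\gamma N}w.
\]
At $\rho=s_1$ this is at most $C\gamma(w+e^{-\lambda s})$, because $\tilde w^2\le2w$ and $2e^{-\gamma N}\le w$.

\emph{The conditional variance.} Let $\zeta$ be $e^{-\gamma h}$, or $e^{-\gamma S}$ extended to $\Z$ by $e^{-\gamma\Lambda}$. Let $p_\rho$ be the kernel of $e^{\rho\cA}$ on $\Z$, and set $\Gamma_\rho=p_\rho*\zeta_r$. Then $\E\Gamma_{s_1}\le w+e^{-\lambda s}$ and $\E[\zeta_{r+\rho}|\cF_r]\le\Gamma_\rho$. For the bridge, the latter holds because $\Gamma_\rho\ge e^{-\gamma\Lambda}$ dominates the boundary values.

Neighbouring values of $\Gamma_\rho$ differ by a factor at most $e^\gamma$. The kernel is symmetric and unimodal, and $p_\rho(j)\ge cp_\rho(0)$ for $j^2\le\kappa\rho$. Take $m=\lfloor\sqrt{\kappa\rho}\wedge\gamma^{-1}\rfloor$. Each term of the convolution $p_\rho*\Gamma_{\rho'}$ is then dominated, up to a constant, by each of $m+1$ consecutive terms. Therefore
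\[
p_\rho(j)\Gamma_{\rho'}(k-j)\le C\big(\sqrt{\gamma/\rho}+\gamma\big)\Gamma_{\rho+\rho'}(k).
\]
Let $Q$ be the supremum of $\mathrm{Var}(\zeta_{r+\rho}(k)|\cF_r)/\Gamma_\rho(k)^2$ over $k$ and $\rho\le s_1$. It is finite by the Poisson bound on the number of jumps. The Dirichlet kernel is bounded by $p$, so the mild form of \eqref{Eq:HC} gives
\[
Q\le C\gamma(1+Q)\int_0^{s_1}\big(\sqrt{\gamma/\rho}+\gamma\big)d\rho\le C\gamma\log(1/\gamma)(1+Q).
\]
Thus $Q\le C\gamma\log(1/\gamma)$. It follows that $\E|\zeta_s-\E[\zeta_s|\cF_r]|$ obeys the stated bound.
\end{proof}

\section{Comparison with the TASEP}\label{Sec:Comp}

Let $\nu$ be the law of the path with $h(0)=0$ and i.i.d.\ slopes of mean $v$. This law of the slopes is invariant for every $\delta$. Fix finitely many sites $j_i,j'_i$ and reals $\theta_i,\theta'_i$ with $\sum\theta_i=\sum\theta'_i$, and put
\[
\Psi_\delta(m)=\E_\nu\exp\Big(\mathrm i\sum_i\theta_ih_s(j_i+m)-\mathrm i\sum_i\theta'_ih_0(j'_i)\Big).
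\]
The following bound has the form of Newman's inequality for associated variables~\cite{New}.

\begin{proposition}\label{Prop:Comp}
For all $\delta,s\ge0$,
\[
\sum_{m\in\Z}|\Psi_\delta(m)-\Psi_0(m)|\le\delta s\,\|\theta\|_1\|\theta'\|_1.
\]
\end{proposition}

Let $h^+\ge h^-$ be two paths that differ exactly at $k$. We write $\nabla_kF=F(h^+)-F(h^-)$, and define the influence
\[
\cI_s(k,j)=\E[h^+_s(j)-h^-_s(j)]\ge0.
\]
It is a function of the initial slopes $\sigma_i$ with $i\notin\{k,k+1\}$.

\begin{lemma}\label{Lem:Influence}
For every $\delta\ge0$, the function $\cI_s(k,j)$ is non-decreasing in $\sigma_i$ for $i>k+1$ and non-increasing in $\sigma_i$ for $i<k$. Moreover $\sum_k\nu(\cI_s(k,j))=\sum_j\nu(\cI_s(k,j))=2$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{Prop:Comp}]
Let $h^k$ be $h$ with its corner at $k$ flipped, if there is one. The generator is $L^\delta=\sum_kL^\delta_k=L^0+\delta L^{\rm sym}$, where $L^{\rm sym}F(h)=\sum_k(F(h^k)-F(h))$. We mark with $\downarrow$ the \emph{downward} dynamics, in which the two rates are exchanged. For a measure $\mu$ invariant under flips, the substitution $h\mapsto h^k$ gives
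\begin{equation}\label{Eq:Adjoint}
\mu(G\,L_kF)-\mu(F\,L_k^\downarrow G)=\tfrac12\mu\big(FG(\sigma_k-\sigma_{k+1})\big).
\end{equation}

Let $F_r$ be the function $\exp(\mathrm i\sum\theta_ih(j_i+m))$ evolved for time $r$ by the semigroup of $L^\delta$. Let $G_r$ be $\exp(-\mathrm i\sum\theta'_ih(j'_i))$ evolved by that of $L^{0,\downarrow}$. Since $\sum\theta_i=\sum\theta'_i$, the products below depend only on the slopes, and flips preserve their law. So \eqref{Eq:Adjoint} applies to $\nu$, and the sum of its right side over $k$ telescopes to zero. Hence
\[
\frac d{dr}\nu(G_rF_{s-r})=-\delta\,\nu(G_rL^{\rm sym}F_{s-r})=\frac{\delta\chi}4\sum_k\nu(\nabla_kG_r\,\nabla_kF_{s-r}).
\]
We have $\nu(G_0F_s)=\Psi_\delta(m)$. The same identity with $\delta=0$ shows that $\nu(G_sF_0)=\Psi_0(m)$. Since $h^+_r\ge h^-_r$,
\[
|\nabla_kF_{s-r}|\le\sum_i|\theta_i|\,\cI_{s-r}(k,j_i+m),\qquad
|\nabla_kG_r|\le\sum_i|\theta'_i|\,\cI^\downarrow_r(k,j'_i),
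\]
where $\cI^\downarrow$ is the influence of the TASEP evaluated at $-\sigma$. By Lemma~\ref{Lem:Influence}, $\cI$ and $\cI^\downarrow$ are monotone in opposite directions in every slope. The Harris inequality gives $\nu(\cI\,\cI^\downarrow)\le\nu(\cI)\nu(\cI^\downarrow)$. Summing over $m$ and then over $k$ produces two factors $2$. It remains to integrate over $r\in[0,s]$.
\end{proof}

To prove Lemma~\ref{Lem:Influence} we use a smoothed version of $\one\{h\ge b\}$. It is built from the Gibbs weights of Hall--Littlewood line ensembles~\cite{CD}; see~\cite{CFG} for related dualities. Set
\[
\psi(n)=\one_{n\ge0}\prod_{i>n}(1-\tau^i),\qquad
\omega(m,n)=\begin{cases}\one_{m\ge1}(1-\tau^m),&n=m-1,\\1,&n\in\{m,m+1\}.\end{cases}
\]
Let $b^c(i)=c-|i-j|$ with $c\in j+2\Z$, and let $b\le b^c$ be a path that differs from $b^c$ at finitely many sites. With $n_i=(h(i)-b(i))/2$, define
\[
D(h,b)=\psi(n_k)\prod_{i\ge k}\omega(n_i,n_{i+1})\prod_{i\le k}\omega(n_i,n_{i-1})\in[0,1].
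\]
Only finitely many of the factors $\omega$ differ from $1$. The value does not depend on $k$, because $\psi(m)\omega(m,n)=\psi(m\wedge n)$ is symmetric in $m$ and $n$.

\begin{lemma}\label{Lem:Dual}
Let $b^c_s$ follow the downward dynamics from $b^c$. Then
\[
\E\,\psi\big((h_s(j)-c)/2\big)=\E\,D(h_0,b^c_s).
\]
\end{lemma}

\begin{proof}
Taking $k=j$ shows that $D(h,b^c)=\psi((h(j)-c)/2)$. For any $k$, write
\[
D=\psi(n_k)\,\omega(n_k,n_{k-1})\,\omega(n_k,n_{k+1})\,D_k^{\rm out},
\]
where $D^{\rm out}_k$ does not involve $n_k$.

Suppose exactly one of $h,b$ has a corner at $k$. Then $\{n_{k-1},n_{k+1}\}=\{n-1,n\}$ for some $n$. Both possible values of $n_k$ give $D=\psi(n-1)D_k^{\rm out}$, so the flip has no effect.

Suppose both have a corner at $k$. Then $n_{k-1}=n_{k+1}=n$, and $D=0$ unless $n\ge0$. For $n\ge0$ the values of $D$ are $\psi(n)D_k^{\rm out}$ times the following, with $0^0=1$:
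\begin{equation}\label{Eq:Table}
\begin{array}{c|cc}
&b\text{ has a maximum}&b\text{ has a minimum}\\\hline
h\text{ has a maximum}&1&1-\tau^{n+1}\\
h\text{ has a minimum}&1-\tau^n&1
\end{array}
\end{equation}
Apply $L_k$ in the variable $h$, or $L_k^\downarrow$ in the variable $b$. In both cases we obtain $-\delta\tau^n$ on the diagonal, $\delta\tau^{n+1}$ at the top right and $(1+\delta)\tau^n$ at the bottom left. Thus $LD(\cdot,b)(h)=L^\downarrow D(h,\cdot)(b)$.

Only the corners of $b$ contribute to either side, and their number has all moments at bounded times. So $\E D(h_r,b^c_{s-r})$, with the two processes independent, is constant in $r$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lem:Influence}]
We have $\sum_n(\psi(n+1)-\psi(n))=1$. So Lemma~\ref{Lem:Dual} and \eqref{Eq:Table} give
\[
\cI_s(k,j)=2\sum_c\sum_b\big[\P(b^c_s=b)-\tau\P(b^c_s=b^k)\big]\,\tau^n\psi(n)\,D_k^{\rm out}(h,b),
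\]
where $b$ ranges over paths with a maximum at $k$ and $n\ge0$.

The bracket is non-negative. This is clear if $\delta=0$. Otherwise we use the monotonicity of the density of a reversible chain started from its top state, as in~\cite{PW}. The downward chain is reversible for the weight $\tau^{-|b|}$, where $|b|$ is the number of flips separating $b$ from $b^c$. The bracket therefore equals
\[
\tau^{-|b|}\big[P^\downarrow_s(b,b^c)-P^\downarrow_s(b^k,b^c)\big].
\]
This is non-negative because $b^k\le b$ and $b^c$ is the maximal state.

Now fix $h(k\pm1)$, and change $\sigma_i$ from $-1$ to $+1$ for some $i>k+1$. This raises $n_{i'}$ by one for all $i'\ge i$. The factor $\omega(n_{i-1},n_i)$ becomes $1$. The later factors do not decrease, since $\omega(m+1,n+1)\ge\omega(m,n)$. So $D_k^{\rm out}$ does not decrease, and neither does $\cI_s(k,j)$. The case $i<k$ is symmetric.

Finally, with $\phi(\sigma)=\E[h_s(j)-h_0(j)]$,
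\[
\nu(\cI_s(k,j))=2\,\one_{k=j}+\frac2\chi\,\nu\big(\phi\,(\sigma_k-\sigma_{k+1})\big).
\]
The sum over $k$ telescopes to $2$, since $\nu(\phi\sigma_k)\to v\,\nu(\phi)$ as $|k|\to\infty$. Translation invariance gives the sum over $j$.
\end{proof}

Let $B^\eps$ be the profile at time $0$ of a path with law $\nu$. Let $B$ be a two-sided Brownian motion of variance $2$, independent of $\cL$. For the TASEP, it is known that for every $t>0$
\begin{equation}\label{Eq:Stat}
(B^\eps,H_tB^\eps)\longrightarrow(B,\cL_tB)\quad\text{in law in }C(\R)^2.
\end{equation}
This is due to~\cite{MQR} for $v=0$. For every $v$ it is contained in the case $q=0$ of~\cite{ACH2}.

\begin{corollary}\label{Cor:Stat}
The convergence \eqref{Eq:Stat} holds under \eqref{Eq:Sharp}.
\end{corollary}

\begin{proof}
Both components have random walk increments, so it suffices to treat finite-dimensional distributions. Up to a deterministic phase, their characteristic functions have the form $\Psi_\delta(0)$ with $\|\theta\|_1,\|\theta'\|_1=O(\eps^{1/2})$. The constraint $\sum\theta_i=\sum\theta'_i$ is met by adding the site $j'=0$, where $h_0$ vanishes.

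The bound of Proposition~\ref{Prop:Comp} is then $O(\delta\eps^{-1/2})=o(\eps^{-1})$. So there is $m=o(\eps^{-1})$ with $\Psi_\delta(m)-\Psi_0(m)\to0$. For both processes the slopes at time $s$ are i.i.d., and hence a shift by $m$ changes the values of the profile by $o_\P(1)$.
\end{proof}

\section{KPZ fixed point fluctuations}\label{Sec:DL}

We assume \eqref{Eq:Sharp} throughout this section. For a profile $f$ and an interval $I$, let $f^I$ be the smallest profile that agrees with $f$ on $I$. Endpoints are rounded to the lattice, which changes profiles by $O(\eps^{1/2})$. A Lipschitz function is identified with a profile at uniform distance $O(\eps^{1/2})$ from it. The two slopes that a profile can take are $2\beta_\pm$, where $\beta_\pm=(v\pm1)/(\chi\eps^{1/2})$. The next two lemmas are proved in the Appendix.

\begin{lemma}\label{Lem:Cut}
Fix $T$. For every profile $f$ and point $z$ there is a random variable $X\ge0$ such that
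\[
H_tf\le\big(H_tf^{(-\infty,z]}\vee H_tf^{[z,\infty)}\big)+X\quad\text{on }[0,T]\times\R,
\]
and $\E X^2\to0$ uniformly in $f$ and $z$.
\end{lemma}

\begin{lemma}\label{Lem:Tail}
Let $t\le T$ and $\beta\in(\beta_-,\beta_+)$, and let $I,J$ be intervals of length at most $1$. If $f(x)\le c+2\beta x$ on $I$, then for all $r$
\[
\P\big(\exists y\in J:\ H_tf^I(y)\ge c+2\beta y+\beta^2t+r\big)\le Ce^{-r},\qquad C=C(v,T).
\]
\end{lemma}

From~\cite[Cor.~10.7]{DOV} we use the following bound. For $t'<t$ in a bounded set, and with a random constant $\mathfrak C$,
\begin{equation}\label{Eq:Shape}
\Big|\cL(x,t';y,t)+\frac{(x-y)^2}{t-t'}\Big|\le\mathfrak C\,(t-t')^{1/4}\log^2(2+|x|+|y|).
\end{equation}

\subsection{One continuous initial condition}

\begin{lemma}\label{Lem:Loc}
Fix $A,a,K,\eta>0$ and $0<t<1/a$. Uniformly over profiles $f\le A+ax^2$,
\[
\lim_{M\to\infty}\liminf_{\eps\to0}\P\Big(H_tf\le\big(H_tf^{[-M,M]}+\eta\big)\vee(-M)\text{ on }[-K,K]\Big)=1.
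\]
\end{lemma}

\begin{proof}
Take $M$ to be an integer and put $4c=1/t-a$. Let $j_-$ and $j_+$ be the extreme integers in $(t\beta_-,t\beta_+)$. Apply Lemma~\ref{Lem:Cut} at $\pm M$, and then at successive integers outwards, up to $j_\pm$. This gives
\begin{equation}\label{Eq:Pieces}
H_tf\le\big(H_tf^{[-M,M]}+Y\big)\vee\max_j\big(H_tf^{I_j}+Y_j\big).
\end{equation}
Here $I_j$ is a unit interval or one of two half-lines, and $j$ is its endpoint closest to $0$. We have $\|Y\|_2=o(1)$ and $\|Y_j\|_2\le o(1)|j|$. By Chebyshev's inequality, with probability tending to one, $Y\le\eta$ and $Y_j\le cj^2$ for all $j$.

For a unit interval, use Lemma~\ref{Lem:Tail} with $\beta=j/t$ and $r=cj^2$. On $I_j$ we have $f(x)-2\beta x\le(a-2/t)j^2+O(|j|)$. So, for $M$ large,
\begin{equation}\label{Eq:Piece}
\P\Big(\sup_{[-K,K]}H_tf^{I_j}\ge-2cj^2\Big)\le Ce^{-cj^2}.
\end{equation}
Next, $f^{[j_+,\infty)}$ lies below the line of slope $2\beta_+$ through $(j_+,f(j_+))$. That line is the profile of a path without corners, which does not move. Therefore, on $[-K,K]$,
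\[
H_tf^{[j_+,\infty)}(y)\le f(j_+)+2\beta_+(y-j_+)+\beta_+^2t+o(1)\le-2cj_+^2.
\]
The other half-line is treated in the same way. We conclude by summing \eqref{Eq:Piece} over $|j|\ge M$.
\end{proof}

\begin{proposition}\label{Prop:One}
Theorem~\ref{Th:DL}(a) holds for a single datum.
\end{proposition}

\begin{proof}
By translation we may assume $t'=0$ and $f(0)=0$. Fix $K,R>0$ and $\eta\in(0,1)$. Let $E_\eps$ be the event that $|B^\eps-f|<\eta$ on $[-M,M]$, and define $E$ in the same way for $B$. The event $E$ has positive probability, and we choose $\eta$ so that it is a continuity set for every integer $M$. By Corollary~\ref{Cor:Stat}, the law of $H_tB^\eps$ given $E_\eps$ converges to that of $\cL_tB$ given $E$. The conditioning does not affect the laws of $H_tf^\eps$ and $\cL_tf$.

The increments of $B^\eps$ outside $[-M,M]$ are independent of $E_\eps$, and $ax^2\ge aM^2+2aM(|x|-M)$. So, given $E_\eps$, we have $B^\eps\le A+2+ax^2$ everywhere, with probability tending to one as $\eps\to0$ and then $M\to\infty$. Thus Lemma~\ref{Lem:Loc} applies to both $f^\eps$ and $B^\eps$. These profiles differ by at most $2\eta$ on $[-M,M]$. By monotonicity,
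\[
\big|H_tf^\eps\vee(-R)-H_tB^\eps\vee(-R)\big|\le3\eta\quad\text{on }[-K,K],
\]
with conditional probability tending to one in the same limit. By \eqref{Eq:Shape}, the same is true of $\cL_tf$ and $\cL_tB$ given $E$.

Let $\eps\to0$, then $M\to\infty$, then $\eta\to0$. We find that $H_tf^\eps\vee(-R)$ converges in law to $\cL_tf\vee(-R)$ in $C([-K,K])$. Since $R$ and $K$ are arbitrary, the proof is complete.
\end{proof}

\subsection{Joint convergence}

Let $\mathbb T\subset\R$ be countable and dense. Let $\mathrm{NW}$ be the set of functions that take rational values on a non-empty finite set of rationals and equal $-\infty$ elsewhere. We use the following theorem of Dauvergne and Zhang~\cite[Thm.~1.3, Rem.~1.4]{DZ}. Let $\cK_{t',t}g$ be random upper semicontinuous functions, indexed by $t'\le t$ in $\mathbb T$ and $g\in\mathrm{NW}$, such that:
\begin{enumerate}
\item $\cK_{t',t}g$ has the law of $\cL_{t-t'}g$;
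\item the operators attached to disjoint time intervals are independent;
\item for $t''\le t'<t$, if $g\le\cK_{t'',t'}g'$ then $\cK_{t',t}g\le\cK_{t'',t}g'$;
\item $\cK_{t',t}(g+c)=\cK_{t',t}g+c$ for rational $c$.
\end{enumerate}
Then there is a directed landscape such that, almost surely, $\cK_{t',t}g=\cL_{t',t}g$ for all $t'<t$ and all $g$.

\begin{proof}[Proof of Theorem~\ref{Th:DL}(a)]
Let the clocks run for all real times, and let $\mathbb T$ contain the times in the data. For $g\in\mathrm{NW}$ put $g_n(x)=\max_z(g(z)-n|x-z|)$. Add to the data the function $0$ and all the $g_n$, for all pairs of times in $\mathbb T$. By Proposition~\ref{Prop:One} the evolved profiles are jointly tight. Pass to a subsequence and a coupling under which they converge almost surely, and denote the limits by $K_{t',t}f$. Define $\cK_{t,t}g=g$, and $\cK_{t',t}g=\inf_nK_{t',t}g_n$ for $t'<t$.

Property 1 holds because $\cL_{t',t}g_n\downarrow\cL_{t',t}g$. Properties 2 and 4 are inherited from the discrete dynamics. For property 3, suppose that some profiles $f^\eps$, possibly random, converge locally uniformly to $f$, and that $H_{t',t}f^\eps\to F$. We claim that
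\begin{equation}\label{Eq:Claim}
g\le f\quad\Longrightarrow\quad\cK_{t',t}g\le F.
\end{equation}
Apply Lemma~\ref{Lem:Cut} to $g_n$ at the points $z\pm\eta$, for all $z$ with $g(z)>-\infty$. For $\eta$ small and $n$ large, we have $g_n\le f+o_\eta(1)$ on the intervals $[z-\eta,z+\eta]$, and $g_n\le\max g-n\eta$ elsewhere. By monotonicity,
\[
K_{t',t}g_n\le\big(F+o_\eta(1)\big)\vee\big(K_{t',t}0+\max g-n\eta\big).
\]
Letting $n\to\infty$ and then $\eta\to0$ proves \eqref{Eq:Claim}. For $t''<t'$, property 3 follows by taking $f^\eps=H_{t'',t'}g'_m$ and letting $m\to\infty$. For $t''=t'$ it follows from $g_n\le g'_n$.

So $\cK$ is given by a landscape $\cL$. For each original datum, \eqref{Eq:Claim} and continuity yield $K_{t',t}f\ge\cL_{t',t}f$. The two sides have the same law by Proposition~\ref{Prop:One}, so they are equal. This identifies every subsequential limit.
\end{proof}

\subsection{Semicontinuous initial conditions}

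\begin{proof}[Proof of Theorem~\ref{Th:DL}(b)]
By (a), we can work on a space where $Hg\to\cL g$ almost surely for the countably many Lipschitz functions $g$ used below. We prove convergence in probability on this space, which gives joint convergence. To lighten notation take $t'=0$. The inequalities below are meant locally uniformly.

\emph{Upper bound.} For $M$ large let $g(x)=1/n+\max_{|z|\le M}(f(z)-n|x-z|)$. For small $\eps$ we have $(f^\eps)^{[-M,M]}\le g$. As $n\to\infty$, $\cL_tg$ decreases to a continuous limit that is at most $\cL_tf$. Dini's theorem and Lemma~\ref{Lem:Loc} give
\begin{equation}\label{Eq:Upper}
H_tf^\eps\le\cL_tf+o_\P(1).
\end{equation}

\emph{Reduction to a wedge.} We have $H_tf^\eps\ge H_t(f^\eps)^{\{x_\eps\}}$. Moreover $\cL_tf$ is a locally uniform increasing limit of finite maxima of the functions $f(x)+\cL(x,0;\cdot,t)$. So it suffices to prove the lower bound for a single wedge, which we place at the origin. Let $V_s$ start from $V_0(k)=|k|$. Let $W=W_t$ be its profile at time $t$, and put $\mathcal W=\cL(0,0;\cdot,t)$. Lemma~\ref{Lem:Tail} with $\beta=0$ gives
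\begin{equation}\label{Eq:Global}
\P\big(\exists y:\ W(y)\ge r+|y|\big)\le Ce^{-r}.
\end{equation}

\emph{Duality.} Let $h_0$ have a Lipschitz profile $g$, and let $s$ correspond to $t$. Apply Lemma~\ref{Lem:Dual} with $j=\lfloor vs\rfloor$ and $c=vj+\chi s/2-\eps^{-1/2}r+O(1)$. Since $\psi\le\one_{[0,\infty)}$, the left side is at most $\P(H_tg(0)\le r+o(1))$. On the right side we may take $b^c_s(k)=c-V_s(j-k)$, so that
\[
2n_k=\eps^{-1/2}\big(r-g(x)-W(-x)\big)+O(1),\qquad x=\chi\eps k/2.
\]
Suppose that $g(x)+W(-x)\le r-\eta(1+|x|)$ for all $x$. Then, by \eqref{Eq:Log},
\[
1-D\le(1+\delta)\tau^{n_0}+2\sum_k\tau^{n_k}\le C\eps^{-1}\exp\big(-\eta\gamma\eps^{-1/2}/2\big)\longrightarrow0.
\]
So the upper limit of the probability of this event is at most $\P(\cL_tg(0)\le r)$. By the symmetries of the landscape, $x\mapsto\cL(-x,0;0,t)$ has the law of $\mathcal W$. Replace $g(x)$ by $g(-x)-\eta(1+|x|)$ and let $\eta\to0$. We obtain
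\begin{equation}\label{Eq:Lower}
\limsup_{\eps\to0}\P\big(\sup(g+W)\le r\big)\le\P\big(\sup(g+\mathcal W)\le r\big),\qquad r\in\R.
\end{equation}

Take $g=-n|\cdot-y|$ with $n\ge2$. By \eqref{Eq:Upper} and \eqref{Eq:Global}, $\sup(g+W)\le\sup(g+\mathcal W)+o_\P(1)$. Comparing the expectations of their arctangents through \eqref{Eq:Lower}, we see that the difference of the two suprema tends to $0$ in probability. Take $n$ large and use \eqref{Eq:Global} again. For every open interval $J\ni y$ we get
\begin{equation}\label{Eq:Local}
\sup_JW\ge\mathcal W(y)-o_\P(1).
\end{equation}

\emph{Uniformity.} Compare the slopes of $V$ with those of any other path. Initially, all the negative differences lie to the left of all the positive ones. A ring sorts two adjacent slopes in the same order in both paths. It can therefore annihilate two opposite differences, but it cannot exchange them or create new ones. So the ordering persists, and $W-H_t0$ is quasi-concave. For $y_1\le y\le y_2$ this gives
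\[
W(y)\ge W(y_1)\wedge W(y_2)-\operatorname{osc}_{[y_1,y_2]}H_t0.
\]
Use \eqref{Eq:Local} to choose $y_1$ and $y_2$ in the two cells of a fine grid adjacent to that of $y$. Since $H_t0$ converges in $C(\R)$, we conclude that $W\ge\mathcal W-o_\P(1)$.
\end{proof}

\subsection{Uniformity in time}

\begin{proof}[Proof of Theorem~\ref{Th:DL}(c)]
Fix $T<1/a$ and $K$. A change of $t$ amounts to a change of $\eps$. So (b) shows that $W_t(0)\to t^{1/3}\cL(0,0;0,1)$ in law, uniformly for $t$ in compact subsets of $(0,\infty)$. Let $\vartheta$ be a stopping time, and let $y$ and $t>\vartheta$ be known at that time. Comparison with a wedge gives
\begin{equation}\label{Eq:Stop}
H_tf(y)\ge H_\vartheta f(y)+W'_{t-\vartheta}(0)-o(1),
\end{equation}
where $W'$ is a copy of $W$ independent of the past.

Consider first the stationary process, and put $t_i=iT/n$. Let $\vartheta$ be the first time $t$, say in $[t_i,t_{i+1})$, at which $H_tB^\eps(y)\ge H_{t_i}B^\eps(y)+2\eta$ for some $|y|\le K$. For $n$ large and $\eps$ small, \eqref{Eq:Stop} gives
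\[
\P(\vartheta\le T)\le2\,\P\Big(\max_{i\le n}\sup_{[-K,K]}\big(H_{t_{i+2}}B^\eps-H_{t_i}B^\eps\big)\ge\eta\Big).
\]
This vanishes as $\eps\to0$ and then $n\to\infty$. Indeed, (a) applies conditionally on $B^\eps$, and $\cL_tB(y)$ is continuous in $(t,y)$.

Under $\nu$, the time reversal of the dynamics is the downward dynamics. So $(r,k)\mapsto h_s(0)-h_{s-r}(-k)$ has the law of $(h_r(k))_{r\le s}$. Applying the last bound to this process shows that, with high probability, $H_tB^\eps\ge H_{t_{i+1}}B^\eps-2\eta-o(1)$ on each $[t_i,t_{i+1}]\times[-K,K]$. Therefore \eqref{Eq:Stat} holds for the uniform topology on $[0,T]\times[-K,K]$.

Next, run the proof of Lemma~\ref{Lem:Loc} with a fixed $t\in(T,1/a)$. Inequality \eqref{Eq:Pieces} and the bounds for the half-lines hold at all earlier times. By \eqref{Eq:Stop}, there is a constant $C'$ such that $Hf^{I_j}$ exceeds $-2cj^2+C'$ somewhere in $[0,T]\times[-K,K]$ with at most twice the probability in \eqref{Eq:Piece}. So Lemma~\ref{Lem:Loc} holds on $[0,T]\times[-K,K]$. The proof of Proposition~\ref{Prop:One} now applies unchanged to functions on this rectangle.
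\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Bridge}]
Since $|v|\le(1+v^2)/2$, the assumed inequality also holds at earlier times. By Theorem~\ref{Th:DL}, $h\le\Lambda-cN/2$ with high probability on the sets considered. There $S=h$ by Proposition~\ref{Prop:Wall}.
\end{proof}

\section{Fluctuations of the flat bridge}\label{Sec:Flat}

Let $h_0(k)=k\bmod2$ on $\Z$, and define $\hat u^N$ like $u^N$, with $h$ in place of $S$. Put $\xi_s=e^{\lambda s-\gamma h_s}$.

\begin{proposition}\label{Prop:Gauss}
For $\alpha>1/3$, the finite-dimensional distributions of $\hat u^N$ converge to those of $u$. This also holds along convergent sequences of points of $(0,\infty)\times\R$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{Th:Flat}]
For $\alpha<1/3$, apply Theorem~\ref{Th:DL}(c) with $v=0$ and $\eps=\ell^{-2}$. It gives $\hat u^N\to u$ for the locally uniform topology. For $\alpha=1/3$, $\xi_{4Nt}(N+x\ell^2)$ converges in that topology to $Z$ by~\cite{BG}, and $Z>0$ by~\cite{Mue}. Since $\gamma\ell=2$ and $4N(\lambda-\gamma/2)\to-2/3$, we again have $\hat u^N\to u$. For $\alpha>1/3$ we use Proposition~\ref{Prop:Gauss}. Part (i) now follows from the last assertion of Proposition~\ref{Prop:Wall}.

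For (ii), let $X_N=\ell^{-1}(2Nt_N-h_{4Nt_N}(k_N))$. By periodicity it converges in law to $u(t,0)$. If $\alpha<1/3$, the error in (ii) is $O_\P(\gamma^{-1})$ by \eqref{Eq:Wall}, and $\gamma^{-1}=o(\ell)$. If $\alpha\ge1/3$, the variables $1/\xi_{4Nt_N}(k_N)$ are tight, and $s_1=o(N)$. Proposition~\ref{Prop:Soft} then gives
\[
e^{-\gamma S}=(e^{-\gamma h}+w)\Big(1+O_\P\big(\sqrt{\gamma\log(1/\gamma)}\big)\Big).
\]
The error in (ii) is therefore $O_\P(N^{\alpha/2}\sqrt{\log N})=o_\P(\ell)$.

For (iii), take $t_N=\frac12+r\ell/(2N)$ and $k_N=\lfloor N+x\ell\rfloor$. Since $\hat u^N$ converges locally uniformly, the variables $X_N$ attached to finitely many pairs $(r,x)$ converge jointly to the same $u(\frac12,0)$. It remains to note that $\gamma\ell\to\infty$ if $\alpha<1/3$, and $\gamma\ell=2$ if $\alpha=1/3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Gauss}]
Here $4N=\gamma\ell^4$, $\gamma\ell\to0$ and $\kappa\gamma\to1/2$. All bounds are uniform in $k$ and $s\le CN$. Let $\bar p_s$ be the kernel of $e^{s\kappa\Delta}$, and let $c_s(k)$ be the indicator of a corner at $k$. By \eqref{Eq:HC},
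\[
\xi_s=1+O(\gamma)+\int_0^s\bar p_{s-r}*d\bar M_r,\qquad d\langle\bar M(k)\rangle=(2\gamma+O(\gamma^2))\,\xi^2c\,dr.
\]
Since $\sum\bar p_r^2\le C\sqrt{\gamma/r}$, we get $\E(\xi-1)^2\le C(\gamma\ell)^2(1+\sup\E\xi^2)$. Hence $\E(\xi-1)^2\le C(\gamma\ell)^2$. Put $\bar h_s=h_s-s/2$. As $\lambda s/\gamma-s/2=O(\gamma^3\ell^4)=o(\ell)$,
\begin{equation}\label{Eq:Lin}
-\frac{\bar h_s}\ell=\frac1{\gamma\ell}\int_0^s\bar p_{s-r}*d\bar M_r+o_\P(1).
\end{equation}

We next show that $c$ averages to $1/2$. Inspecting the local shapes gives
\[
d\bar h=(\delta+\tfrac12)\Delta\bar h\,ds+(c-\tfrac12)\,ds+dM',\qquad d\langle M'(k)\rangle\le4(1+\delta)\,ds.
\]
The mild form shows that $\bar h/N$ is bounded in $L^2$. By \eqref{Eq:Lin} it tends to $0$ in probability, and hence in $L^1$. Let $\phi\in C_c^\infty((0,\infty)\times\R)$, test the equation against $\phi(s/4N,(k-N)/\ell^2)$, and sum by parts. We get
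\[
\E\Big|\frac1{4N\ell^2}\int\sum_k\phi\,(c-\tfrac12)\,ds\Big|\le\frac CN\sup\E|\bar h|+C\sqrt{\frac\delta{N\ell^2}}\longrightarrow0.
\]
Since $c$ is bounded, this extends to weights that converge in $L^1$.

A linear combination of the stochastic integrals in \eqref{Eq:Lin} is the terminal value of a martingale. In rescaled variables its bracket is $(2+o(1))\iint\Phi_N^2\,\xi^2c\,dt\,dx$, where $\Phi_N$ is a combination of the kernels $\ell^2\bar p$. By the local limit theorem and the bound on $\sum\bar p_r^2$, the function $\Phi_N$ converges in $L^2$ to the corresponding combination $\Phi$ of heat kernels. So the bracket converges in probability to $\iint\Phi^2$. The jumps are bounded by $C\xi/\ell$, and $\xi\to1$ in $L^2$, so the Lindeberg condition holds. The martingale central limit theorem concludes the proof.
\end{proof}

\section{Appendix}

\subsection{Cutting an initial condition}

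The argument compares the labels of discrepancies with a blocking measure. Related arguments appear in~\cite{BS,QS}.

\begin{proof}[Proof of Lemma~\ref{Lem:Cut}]
Let $h,h^1,h^2$ start from the profiles $f,f^{(-\infty,z]},f^{[z,\infty)}$. Their slopes satisfy $\sigma^1\ge\sigma\ge\sigma^2$ at all times. Read the values of $\sigma$ from left to right at the \emph{discrepancies}, that is, where $\sigma^1>\sigma^2$. Initially, all the letters $+$ in this word precede all the letters $-$.

A ring between two adjacent discrepancies does not affect $h^1$ or $h^2$. It turns $-+$ into $+-$ at rate $1+\delta$, and does the reverse at rate $\delta$. No other ring changes the word. Encode the word by the Young diagram $\mathcal Y$ of its inversions. Given the trajectories of $h^1$ and $h^2$, $\mathcal Y$ is a time-inhomogeneous Markov chain whose moves are reversible for the finite measure $\tau^{|\mathcal Y|}$. It starts from the empty diagram, so its law is bounded by this measure at time $0$, and hence at all times. Therefore
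\[
\E e^{\gamma|\mathcal Y_r|}\le\prod_{i\ge1}(1-e^{-\gamma i})^{-1}\le e^{\pi^2/(6\gamma)}.
\]

Now $(h^1-h)(k)/2$ counts the letters $-$ to the left of $k$, and $(h^2-h)(k)/2$ counts the letters $+$ to its right. So $h^1\wedge h^2-h\le2d$, where $d$ is the side of the largest square in $\mathcal Y$. Only the removal of one particular box can decrease $d$, and this happens at rate at most $1+\delta$. Considering the time spent in $\{d\ge m\}$, we get
\[
\P\Big(\sup_{r\le s}d_r\ge m\Big)\le e\big(1+(1+\delta)s\big)\,e^{2/\gamma-\gamma m^2}.
\]
Let $s$ correspond to $T$ and put $X=2\eps^{1/2}\sup_{r\le s}d_r$. Then
\[
\E X^2\le C\eps(1+\delta)\big(1+\delta+\log(1/\eps)\big),
\]
which tends to $0$ by \eqref{Eq:Sharp}.
\end{proof}

\subsection{A tail bound uniform in the asymmetry}

Identity \eqref{Eq:Eigen} below is a form of the exponential identity of Rains and of Emrah, Janjigian and Sepp\"al\"ainen. Landon and Sosoe~\cite{LS} used such an identity to obtain tail bounds for the exclusion process.

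\begin{proof}[Proof of Lemma~\ref{Lem:Tail}]
Let $\theta=\eps^{1/2}$ and $\bar v=v-\chi\theta\beta\in(-1,1)$. The function $c+2\beta y+\beta^2t$ is the profile of the moving line $c_0+\bar vk+s(1-\bar v^2)/2$, where $c_0=-c/\theta$. Choose $a_-$ and $a_+=a_-+\theta$ so that $\bar v$ is the average of $\tanh$ over $[a_-,a_+]$. Then $|\tanh a_\pm-\bar v|\le\theta$, and
\[
\varrho:=\tfrac12(\tanh a_+-\tanh a_-)=\tfrac12\int_{a_-}^{a_+}(1-\tanh^2)\ge\tfrac12\theta(1-\bar v^2)-\theta^3.
\]

Define a $\sigma$-finite measure $\mu$ on paths by the consistent weights
\[
\mu\big(h=g\text{ on }[i,j]\big)=e^{a_+g(j)-a_-g(i)}\,(2\cosh a_+)^{-j}(2\cosh a_-)^{i}.
\]
Write $\tilde h(k)=h(k)-\bar vk$. Each value of $h(i)$ has mass $e^{\theta\tilde h(i)}$. Given this value, the slopes are independent, with mean $\tanh a_-$ to the left of $i$ and $\tanh a_+$ to its right. Flips preserve $\mu$. Summing \eqref{Eq:Adjoint} with $G=1$ gives $\mu(LF)=-\varrho\,\mu(F)$ when $F$ is the indicator of a cylinder evolved by the semigroup $P_s$. Hence
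\begin{equation}\label{Eq:Eigen}
\mu P_s=e^{-\varrho s}\mu.
\end{equation}

View $I$ and $J$ as sets of $O(\theta^{-2})$ sites. Given the height at one of its sites, the oscillation of $\theta\tilde h$ over either set has bounded exponential moments, by Doob's inequality. Summing over that height gives, for all $c_1$,
\[
\mu\Big(\max_I\tilde h\le c_0\Big)\ge\frac{e^{\theta c_0}}{C\theta},\qquad
\mu\Big(\min_J\tilde h\le c_1\Big)\le\frac{Ce^{\theta c_1}}\theta.
\]
Every path in the first set lies below the path $h_0$ with profile $f^I$, and the second set is decreasing. By monotonicity and \eqref{Eq:Eigen}, the process started from $h_0$ satisfies
\[
\P\Big(\min_J\tilde h_s\le c_1\Big)\le Ce^{\theta(c_1-c_0)-\varrho s}.
\]
Take $c_1=c_0+s(1-\bar v^2)/2-r/\theta$, and use that $s\theta^3$ is bounded.
\end{proof}

\end{document}
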